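\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{natbib}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Wc}{\mathcal W}
\newcommand{\1}{\mathbf 1}
\newcommand{\jb}[1]{\langle#1\rangle}
\renewcommand{\P}{\operatorname{\mathbf P}}
\DeclareMathOperator{\E}{\mathbf E}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Asymptotic expansions for spiked random matrices}
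\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bloemendal and Vir\'ag found the limit laws of the largest eigenvalues of rank one spiked Wishart and $\beta$-Laguerre matrices near the phase transition. We show that each of these laws is the first term of a complete asymptotic expansion. The expansion holds for every $\beta>0$, uniformly in the ratio of the dimensions and over all subcritical and critical spikes. Every correction term is a polynomial differential operator applied to the limit law. In the null case we obtain the optimal rate $(n\wedge p)^{-2/3}$ of convergence to Tracy-Widom($\beta$), and prove the form of the expansion conjectured by Bornemann at $\beta=1,4$. We also treat the Gaussian ensembles. The proof rests on a linear PDE that the eigenvalue distributions satisfy exactly at finite size.
\end{abstract}

\setcounter{tocdepth}{1}
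\tableofcontents

\section{Introduction}

A limit theorem for sample eigenvalues is used at a finite sample size, so it matters how large the error is and what it looks like. For sums of independent variables the answers are the Berry-Esseen theorem and the Edgeworth expansion. This paper gives the corresponding answers for the top eigenvalues in the \textbf{spiked population model}, where one observes $n$ independent $p$-variate Gaussian vectors with covariance $\operatorname{diag}(\ell,1,\dots,1)$.

\citet{BBP} discovered in the complex case that the largest sample eigenvalue undergoes a phase transition at $\ell=1+\sqrt{p/n}$. \citet{BV1} (\textbf{BV}) obtained the limit laws at and below the transition for real data, and indeed for all $\beta>0$, assuming only that $n\wedge p\to\infty$. They built on the stochastic Airy operator of \citet{RRV} (\textbf{RRV}); see \citet{Mo} for another treatment of the real case. The theorem has since been extended to several spikes at $\beta=1,2,4$ \citep{BV2}, to semigroups \citep{LS} and to other signal plus noise models \citep{BGS}. These results identify limits. We know of no rate of convergence in the real critical case.

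More is known in the \textbf{null case} $\ell=1$. With suitable centering, the rate $n^{-2/3}$ was established at $\beta=1,2$ by \citet{EK}, \citet{Ma} and \citet{JM}. \citet{B1,B3} then found a striking structure: there is an expansion in powers of $(n\wedge p)^{-2/3}$ whose terms are combinations of derivatives of the limit law with polynomial coefficients. He proved this at $\beta=2$ for the first ten terms, with $p/n$ bounded away from $0$ and $\infty$ in the Wishart case. He conjectured that both restrictions can be removed, and that the same structure holds at $\beta=1,4$, where his derivation rests on hypotheses. \citet{LMZ} recently proved that an expansion exists to all orders for the GUE and other one-cut unitary ensembles. Away from the classical values of $\beta$, the finite-size corrections we know of concern the eigenvalue density at even $\beta$ \citep{FT,FRS}.

We prove an expansion of this kind to all orders, for all $\beta>0$, and in the presence of a spike.

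In detail, put $\ka=2/\beta$ and let $\nu_1,\dots,\nu_d$ be the sequence $n,\,p-1,\,n-1,\,p-2,\dots$, stopped before its first zero. With independent chi-square variables, set
\[
u_1=\ell\,\chi^2_{\beta\nu_1}/\beta,\qquad u_j=\chi^2_{\beta\nu_j}/\beta\quad(2\le j\le d),
\]
and $u_j=0$ for other $j$. The \textbf{$\ell$-spiked $\beta$-Laguerre ensemble} of BV is the symmetric tridiagonal matrix $S$ of size $n\wedge p$ with
\begin{equation}\label{S}
S_{ii}=u_{2i-1}+u_{2i},\qquad S_{i,i+1}=\sqrt{u_{2i}u_{2i+1}}.
\end{equation}
Let $\lambda_1>\lambda_2>\cdots$ be its eigenvalues. For $\beta=1,2,4$ and $\ell>0$ they have the law of the nonzero eigenvalues of the real, complex or quaternion spiked Wishart matrix (BV, Section 3.1). Note that \eqref{S} makes sense for every real $\ell$.

The limit is the \textbf{stochastic Airy operator} $-d^2/dx^2+x+\frac2{\sqrt\beta}b'_x$ on $\R_+$ with boundary condition $f'(0)=wf(0)$, where $w=\infty$ means $f(0)=0$. With $\Lambda_0<\Lambda_1<\cdots$ its eigenvalues, we write
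\[
F_k(x,w)=\P(-\Lambda_{k-1}\le x),\qquad F_0=0.
\]
Thus $F_1(\cdot,\infty)$ is the \textbf{Tracy-Widom($\beta$)} distribution.

We use the usual scaling with slightly shifted dimensions. Put
\[
n_*=n+\tfrac{1-\ka}2,\qquad p_*=p-\tfrac{1+\ka}2,\qquad
\e=\bigl(n_*^{-1/2}+p_*^{-1/2}\bigr)^{2/3},\qquad a=\frac{\sqrt{p_*}}{\sqrt{n_*}+\sqrt{p_*}},
\]
so that $\e\asymp(n\wedge p)^{-1/3}$. The threshold $\lambda$ and the spike $\ell$ are parametrized by
\begin{equation}\label{scaling}
\lambda(x)=\bigl(\sqrt{n_*}+\sqrt{p_*}\bigr)^2+\sqrt{n_*p_*}\,\e^2x,\qquad \frac1\ell=(1-a)(1+a\e w),
\end{equation}
with $w=\infty$ for $\ell=0$. Finally, let $\Ac$ be the algebra of differential operators generated by $x,\ \del_x,\ \del_w$ and $w\del_w$.

\begin{theorem}\label{t.main}
Fix $\beta>0$. There are operators $D_1,D_2,\ldots\in\Ac$, depending polynomially on $a$, with the following property. For any $k\ge1$, $J\ge0$ and $M>0$ there is a constant $C$ such that
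\begin{equation}\label{main}
\Bigl|\P\bigl(\lambda_k\le\lambda(x)\bigr)-F_k(x,w)-\sum_{j=1}^J\e^j\,D_jF_k(x,w)\Bigr|\le C\e^{J+1}
\end{equation}
for all $x\in\R$, all $n,p\ge C$, and all $\ell\ge0$ with $w\ge-M$. Each $D_jF_k$ is bounded on this range and is defined at $w=\infty$ by continuity. The operators are given by an explicit recursion, and
\[
D_1=\frac{1-2a}{4}\Bigl(2x\,\del_w+\frac2\beta\,\del_w^2\Bigr).
\]
\end{theorem}

The case $J=0$ already gives a rate for each eigenvalue in the main theorem of BV, in its original normalization.

\begin{corollary}\label{c.rate}
Let $m=(n^{-1/2}+p^{-1/2})^{-2/3}$ and $w^\circ=m\bigl(1-\sqrt{n/p}\,(\ell-1)\bigr)$. If $\ell>0$ and $w^\circ\ge-M$, then
\[
\sup_{x}\Bigl|\P\Bigl(\tfrac{m^2}{\sqrt{np}}\bigl(\lambda_k-(\sqrt n+\sqrt p)^2\bigr)\le x\Bigr)-F_k(x,w^\circ)\Bigr|\le C_{\beta,k,M}\,(n\wedge p)^{-1/3}.
\]
\end{corollary}

In the null case the odd powers of $\e$ can be removed altogether.

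\begin{theorem}\label{t.null}
Let $\ell=1$, and define $\e$, $a$, $\lambda(x)$ as above but with $n_*,p_*$ replaced by $n+\frac12-\frac1\beta$ and $p+\frac12-\frac1\beta$. Put $h=\e^2/4$, $\tau=4a(1-a)$ and $F=F_k(\cdot,\infty)$. There are polynomials $P_{ri}(x,\tau)$ with coefficients in $\Q[\beta,\beta^{-1}]$, not depending on $k$, such that for every $J\ge0$
\begin{equation}\label{null}
\P\bigl(\lambda_k\le\lambda(x)\bigr)=F(x)+\sum_{r=1}^Jh^r\sum_{i=1}^{2r}P_{ri}(x,\tau)F^{(i)}(x)+O(h^{J+1})
\end{equation}
as $n\wedge p\to\infty$, uniformly in $x\in\R$ and in $p/n$. The first correction is
\begin{equation}\label{first}
\frac{1-2\tau}{5}\,x^2F'(x)+\frac{\tau-3}{5\beta}\,F''(x),
\end{equation}
and $\sup_x|\P(\lambda_k\le\lambda(x))-F(x)|$ is of exact order $(n\wedge p)^{-2/3}$.
\end{theorem}

\begin{remark}
At $\beta=1,4$ this is Bornemann's conjectured expansion for the $k$th largest eigenvalue (at $\beta=4$, up to his different normalization of $x$). At $\beta=2$ it removes the restrictions on the number of terms and on $p/n$. The shift of the dimensions at $\beta=1,2,4$ and the parameters $h,\tau$ are his. He also formulates the expansion for the generating function in $k$, with a remainder that decays in $x$ and can be differentiated; we do not prove those refinements.
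\end{remark}

The Gaussian ensembles are the case $a=0$. The \textbf{perturbed $\beta$-Hermite ensemble} is the $N\times N$ symmetric tridiagonal matrix with independent $N(0,2/\beta)$ diagonal entries and off-diagonal entries $\chi_{\beta(N-i)}/\sqrt\beta$, with $\sqrt N\mu$ added to the $(1,1)$ entry. For $\beta=1,2,4$ it has the spectrum of a rank one perturbed GOE, GUE or GSE.

\begin{theorem}\label{t.G}
For this ensemble and any $\mu\in\R$ with $w\ge-M$, \eqref{main} holds with $a=0$ and
\[
N_*=N-\tfrac{1+\ka}2,\quad \e=N_*^{-1/3},\quad \lambda(x)=2\sqrt{N_*}+N_*^{-1/6}x,\quad w=N_*^{1/3}\bigl(1-\mu\sqrt{N/N_*}\bigr).
\]
When $\mu=0$, \eqref{null} holds with $\tau=0$ and with $N_*$ replaced by $N+\frac12-\frac1\beta$.
\end{theorem}

We do not pass through the operator limit. BV showed that the limit laws solve a linear PDE in $(x,w)$, and our starting point is that such an equation holds before any limit is taken.

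\begin{theorem}\label{t.pde}
For all $\beta>0$, $n,p\ge2$ and $k$, the function $G=\P(\lambda_k\le\lambda)$ is smooth in $\lambda>0$ and $s=1/\ell\in\R\setminus\{0\}$, and
\begin{equation}\label{pde}
\lambda\frac{\del G}{\del\lambda}+\ka s(1-s)\frac{\del^2G}{\del s^2}+\bigl[\lambda s(1-s)-ps-(n-\ka)(1-s)\bigr]\frac{\del G}{\del s}=0.
\end{equation}
\end{theorem}

Equation \eqref{pde} has close relatives. At $\beta=k=1$ the distribution is a hypergeometric function of matrix argument, for which \citet{Mu} gave a system of PDEs. There is a similar equation for the spiked hard edge limit \citep{RR,Ru}, and \citet{AvM} derived PDEs for gap probabilities from Virasoro constraints. Our derivation, in Section~\ref{s.2}, consists of three integrations by parts in the tridiagonal model.

In the variables \eqref{scaling}, the equation is a polynomial perturbation of that of BV. In Section~\ref{s.3} we construct a formal series of differential operators that carries solutions of the limiting equation to solutions of the perturbed one. The tools come from conformal field theory. A Fourier transform in $w$ turns the equation into a null vector equation of the type of \citet{BPZ}, and the series becomes an irregular vector for the Virasoro algebra. The idea of building one irregular vector as a formal series in the module generated by another is due to \citet{GT}; see \citet{IILZ} and \citet{Na} for existence theorems, and \citet{BBCC} for a related recursion. We prove the version we need. Section~\ref{s.4} bounds the derivatives of $F_k$, and Section~\ref{s.5} shows by the maximum principle that the formal series is asymptotic. Section~\ref{s.6} deduces the results above.

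Two questions remain open. BV prove joint convergence of several eigenvalues, whereas \eqref{pde} involves a single threshold and so gives expansions only for one eigenvalue at a time. We also do not treat the supercritical regime $w\to-\infty$, although \eqref{pde} holds there.

\section{An exact equation for the spiked tridiagonal ensemble}\label{s.2}

\subsection{Three integrations by parts}

\begin{proof}[Proof of Theorem~\ref{t.pde}]
Put $s_1=s$ and $s_j=1$ for $j\ge2$. On the orthant where all $s_ju_j>0$, the vector $u$ has density
\begin{equation}\label{density}
\prod_{j=1}^d\frac{(s_ju_j/\ka)^{\nu_j/\ka}\,e^{-s_ju_j/\ka}}{\Gamma(\nu_j/\ka)}
\end{equation}
with respect to $\prod du_j/|u_j|$. Write $\E_*f=\E f\1_{\{\lambda_k\le\lambda\}}$. The substitution $u\mapsto\lambda u$ moves all dependence on $\lambda$ into the density, so $G$ is smooth. Differentiating and using $\sum\nu_j=np$ gives
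\begin{equation}\label{i1}
\ka\lambda G_\lambda=\E_*\Bigl[np-su_1-\sum_{j\ge2}u_j\Bigr].
\end{equation}
Similarly, with $\xi=n-su_1$,
\begin{equation}\label{is}
\ka sG_s=\E_*\xi,\qquad \ka^2(s\del_s)^2G=\E_*[\xi^2-\ka su_1].
\end{equation}

Next consider a vector field $\dot u_j=u_jP_j(u)$ with polynomial $P_j$. If $f$ is smooth, bounded and constant along the field, then integration by parts against \eqref{density} gives
\begin{equation}\label{ibp}
\E\Bigl[f\sum_j\bigl(\ka u_j\del_jP_j+(\nu_j-s_ju_j)P_j\bigr)\Bigr]=0.
\end{equation}
To justify this, insert a cutoff in the coordinates $\log|u_j|$ and remove it using the finiteness of all moments. By a monotone class argument, \eqref{ibp} extends to bounded measurable functions of the invariants used below.

First take $P_j=u_{j+1}-u_{j-1}$, the lattice of \citet{KvM}. It gives
\[
\dot S_{ii}=S_{i,i+1}^2-S_{i-1,i}^2,\qquad \dot S_{i,i+1}=\tfrac12S_{i,i+1}(S_{i+1,i+1}-S_{ii}).
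\]
That is, $\dot S=[K,S]$ for the antisymmetric tridiagonal matrix with $K_{i,i+1}=S_{i,i+1}/2$, so the characteristic polynomial of $S$ is invariant. We have $\sum u_jP_j=0$, and $\nu_{j-1}-\nu_{j+1}=1$ for $2\le j\le d$ with $\nu_{d+1}=0$. Thus \eqref{ibp} yields
\begin{equation}\label{i2}
\E_*\Bigl[\sum_{j\ge2}u_j-(p-1)u_1+(1-s)u_1u_2\Bigr]=0.
\end{equation}

Now take $P_1=\lambda-u_1$, $P_2=-u_1$ and the other $P_j$ zero. This field preserves $\vartheta=u_2/(\lambda-u_1)$ and $u_3,u_4,\dots$, and a compactly supported smooth function of these quantities is smooth on the whole orthant. The number of eigenvalues above $\lambda$ is almost surely the number of negative pivots in Gaussian elimination on $\lambda-S$. The first pivot is $(\lambda-u_1)(1-\vartheta)$, which is negative exactly when $\vartheta<0$ or $\vartheta>1$. The second is $\lambda-u_3-u_4-u_3\vartheta/(1-\vartheta)$, and the later ones are functions of it and of $u_4,u_5,\dots$. So \eqref{ibp} applies to the event $\{\lambda_k\le\lambda\}$, and
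\begin{equation}\label{i3}
\E_*\bigl[(\lambda-u_1)\xi-(p-1+\ka)u_1+u_1u_2\bigr]=0.
\end{equation}

Use \eqref{i2} and \eqref{i3} to eliminate $\sum_{j\ge2}u_j$ and $u_1u_2$ from \eqref{i1}. The result is
\[
\ka\lambda G_\lambda=\E_*\bigl[p\xi+(1-s)(\ka u_1+u_1\xi-\lambda\xi)\bigr].
\]
Since $s(\ka u_1+u_1\xi)=n\xi-(\xi^2-\ka su_1)$, substituting \eqref{is} gives \eqref{pde}.
\end{proof}

Three special values of the spike lead back to null ensembles.

\begin{fact}\label{f.special}
(i) At $\ell=0$, the nonzero eigenvalues of $S$ are those of the null ensemble with parameters $(p-1,n)$ in place of $(n,p)$.

(ii) As $\ell\to\pm\infty$, one eigenvalue tends to $\pm\infty$ and the others tend to those of the null ensemble with parameters $(n-1,p-1)$.
\end{fact}

\begin{proof}
For $\ell\ge0$ we have $S=W^\dag W$, where $W$ is lower bidiagonal with entries $\sqrt{u_1},\sqrt{u_2},\dots$ in staircase order. At $\ell=0$, delete the zero first row of $W$ and transpose; this gives (i). For (ii), the spike enters only $S_{11}$, and deleting the first row and column of $S$ leaves the stated null ensemble.
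\end{proof}

\subsection{Scaling}

Let $G_k(x,w)=\P(\lambda_k\le\lambda(x))$, and set
\[
\rho=1-2a,\qquad\eta=a(1-a)\e^2,\qquad q(w)=(1+a\e w)\bigl(1-(1-a)\e w\bigr)=1-\rho\e w-\eta w^2.
\]
The edge $\lambda(0)$ equals $\e/\eta^2$, and $\lambda(x)=\lambda(0)(1+\eta x)$. Also $s(1-s)=a(1-a)q$ and $1-2s=q'/\e$. The bracket in \eqref{pde} is
\[
\bigl(\lambda-\lambda(0)\bigr)s(1-s)-\lambda(0)(s-1+a)^2+\tfrac{1+\ka}2(1-2s)=\e^{-1}\bigl(xq-w^2+\tfrac{1+\ka}2q'\bigr).
\]
Multiplying \eqref{pde} by $\eta$, we obtain $\Lc_\e G_k=0$, where
\begin{equation}\label{L}
\Lc_\e=(1+\eta x)\del_x+\ka q\,\del_w^2+\bigl(xq-w^2+\tfrac{1+\ka}2q'\bigr)\del_w.
\end{equation}
At $\e=0$ this is the operator $\Lc_0=\del_x+\ka\del_w^2+(x-w^2)\del_w$ of BV.

The range $1\le\ell\le\infty$ corresponds to the interval
\[
I_\e=[w_-,w_+],\qquad w_-=-\frac1{a\e},\qquad w_+=\frac1{(1-a)\e},
\]
on which $q\ge0$ and $|q'|\le\e$. We set $I_0=\R$. The range $-\infty\le\ell\le1$ corresponds to the short interval $[z_-,z_+]=[-a\e,(1-a)\e]$ in the coordinate $z=1/w$, with $\ell=0$ at $z=0$. By Fact~\ref{f.special}, $G_k$ is jointly continuous on each of these two closed ranges, and with $G_0=0$ we have
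\begin{equation}\label{glue}
G_k\big|_{\ell=+\infty}=G_{k-1}\big|_{\ell=-\infty}.
\end{equation}

\section{The formal solution}\label{s.3}

This section is purely algebraic. Let $\Wc$ be the algebra of differential operators in $x,w$ with polynomial coefficients. The subalgebra $\Ac$ is spanned by the monomials $x^i\del_x^jw^r\del_w^s$ with $r\le s$. Those with $s\ge1$ span a two-sided ideal of $\Ac$, and we write $D\mapsto D^\infty$ for the homomorphism that deletes them. As before $h=\e^2/4$ and $\tau=4a(1-a)$, so that $\eta=\tau h$.

\begin{proposition}\label{p.formal}
There is a formal series $\Dc=1+\sum_{j\ge1}\e^jD_j$, with $D_j\in\Ac$ polynomial in $a$ and $D_j1=0$, such that
\[
\Lc_\e\Dc\in\Wc[[\e]]\,\Lc_0.
\]
The operator $D_1$ is as in Theorem~\ref{t.main}, and $\Dc^\infty=1+\sum_{r\ge1}h^r\sum_{i=1}^{2r}P_{ri}(x,\tau)\del_x^i$ with $P_{ri}$ as described in Theorem~\ref{t.null}.
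\end{proposition}

\subsection{Normal form}

Identify $\Wc$ with the polynomial differential operators in $x,y$ by
\begin{equation}\label{fourier}
x\mapsto x,\qquad \del_x\mapsto T=\del_x+\del_y,\qquad w\mapsto-\ka\del_y,\qquad\del_w\mapsto\zeta/\ka,\qquad\text{where }\zeta=y-x.
\end{equation}
These assignments preserve the commutation relations, and $x+\ka\del_w\mapsto y$. We compute on the half-plane $\zeta>0$, where powers of $\zeta$ make sense, and treat $\e$ as a formal variable. Using $q(w)y=yq(w)-\ka q'(w)$ in \eqref{L}, we find
\[
\Lc_\e\zeta^{-1}=(1+\eta x)\frac T\zeta-\ka(1+\eta y)\bigl(\del_y^2-2g(y)\del_y\bigr)+\frac y\ka-\frac{(1-\ka)\rho\e}{2\ka},
\qquad g(y)=\frac{\rho\e y+(1-\ka)\eta}{2\ka(1+\eta y)}.
\]
Conjugation by $\Gamma=\exp\int_x^yg$ replaces $\del_y$ with $\del_y+g(y)$ and $T$ with $T+g(y)-g(x)$, which removes the term $2g\del_y$. As $g$ is fractional linear, $(1+\eta x)(g(y)-g(x))/\zeta=(1+\eta y)g'(y)$. The term of order zero therefore becomes
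\begin{equation}\label{V}
V(y)=\frac y\ka-\frac{(1-\ka)\rho\e}{2\ka}+(1+\eta y)\bigl(\ka g^2+(1-\ka)g'\bigr)=\frac{y+hy^2-(1-\ka)^2\eta^2/4}{\ka(1+\eta y)},
\end{equation}
where we used $\rho^2\e^2/4+\eta=h$. Now write $(1+\eta x)T/\zeta=(1+\eta y)T/\zeta-\eta T$ and conjugate by $\zeta^\gamma$, with $\gamma=1/(2\ka)$. This gives
\begin{equation}\label{normal}
\Lc_\e\,\Gamma\zeta^{\gamma-1}=\Gamma\zeta^\gamma R_\e,\qquad R_\e=(1+\eta y)B-\eta T+V(y),
\end{equation}
where
\[
B=-\ka\del_y^2+\frac{1}{y-x}\del_x+\frac{\Delta}{(y-x)^2},\qquad\Delta=\frac12-\frac1{4\ka}.
\]
In particular $R_0=B+y/\ka$ and $\Lc_0\zeta^{\gamma-1}=\zeta^\gamma R_0$.

\subsection{A Virasoro module}

Consider the Virasoro algebra
\[
[L_i,L_j]=(i-j)L_{i+j}+\tfrac c{12}(i^3-i)\delta_{i+j,0},\qquad c=13-6(\ka+\ka^{-1}),
\]
over the ring $\Q[\ka,\ka^{-1},\tau]$. Put $A_j=L_{j+2}-\delta_{j1}/\ka$ for $j\ge0$. Commutators among $L_2,L_3,\dots$ involve only $L_5,L_6,\dots$, so there is an induced module $\Mc$ generated by a vector $\Omega$ with $A_j\Omega=0$ for all $j\ge0$. By the Poincar\'e-Birkhoff-Witt theorem, $\Mc$ is free of rank one over the enveloping algebra of the subalgebra spanned by $L_{1-i}$, $i\ge0$. It has the basis of monomials $L_{1-i_1}\cdots L_{1-i_r}\Omega$ with $i_1\ge\dots\ge i_r\ge0$. Call a vector \textbf{normalized} if it has no $\Omega$-component.

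Fix $\omega\in(0,2)$ and give $L_{1-i}$ the \textbf{weight} $i+\omega$. Let $\Mc_N$ be the span of the monomials of total weight at most $N$. Commutators of the $L_{1-i}$ lower the total weight. Hence the associated graded module is a polynomial ring in variables $t_i$, on which $L_{1-i}$ acts as multiplication by $t_i$.

\begin{lemma}\label{l.solve}
(i) $A_j$ maps $\Mc_N$ into $\Mc_{N-j-\omega}$, and acts on the graded module as $\frac{2j+1}\ka\,\del/\del t_j$.

(ii) Suppose that $f_j\in\Mc_{N-j-\omega}$ for all $j\ge0$, and that
\begin{equation}\label{cocycle}
A_if_j-A_jf_i=(i-j)f_{i+j+2}.
\end{equation}
Then there is a unique normalized $v\in\Mc$ with $A_jv=f_j$ for all $j$, and $v\in\Mc_N$.
\end{lemma}

\begin{proof}
For (i) we induct on the length of a monomial, using
\begin{equation}\label{comm}
[L_{j+2},L_{1-i}]=(i+j+1)L_{j+3-i}+\tfrac c{12}\,i(i-1)(i-2)\,\delta_{j,i-3}.
\end{equation}
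If $j\le i-2$, then $L_{j+3-i}$ has weight $i-j-2+\omega<i-j$. If $j\ge i-1$, then $L_{j+3-i}=A_{j+1-i}+\delta_{ij}/\ka$, and by induction $A_{j+1-i}$ changes the weight of a shorter monomial by at most $i-j-1-\omega$. The central term occurs only for $i-j=3$. So \eqref{comm} acts as $\delta_{ij}(2j+1)/\ka$ plus terms that change the weight by strictly less than $i-j$. This proves (i).

For (ii), let $\bar f_j$ be the graded component of $f_j$ of weight $N-j-\omega$. Because $\omega<2$, the right side of \eqref{cocycle} has weight less than $N-i-j-2\omega$. By (i), the polynomial one-form $\sum_j\frac\ka{2j+1}\bar f_j\,dt_j$ is closed. It is therefore $d\bar v$ for a polynomial $\bar v$ of weight $N$. Lift $\bar v$ to $v'\in\Mc_N$. The vectors $f_j-A_jv'$ again satisfy \eqref{cocycle}, since $[A_i,A_j]=(i-j)A_{i+j+2}$, and they satisfy the weight hypothesis with a smaller $N$. Only finitely many weights lie below $N$, so repeating this step produces a solution. Subtracting a multiple of $\Omega$ normalizes it. By (i), the top component of a vector killed by all $A_j$ is constant, which gives uniqueness.
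\end{proof}

Write $V(y)=\sum_{j\ge0}V_jy^j$, where each $V_j$ is a power series in $h$.

\begin{lemma}\label{l.vector}
There is a series $v=\Omega+\sum_{r\ge1}h^rv_r$ with normalized $v_r\in\Mc$ such that
\begin{equation}\label{whit}
(L_{j+2}+\eta L_{j+1})\,v=V_j\,v\qquad\text{for all }j\ge0.
\end{equation}
Each monomial in $v_r$ has at most $2r$ factors, and
\begin{equation}\label{v1}
v_1=\alpha_1L_{-1}\Omega+\alpha_2L_1^2\Omega,\qquad \alpha_1=\frac{1-2\tau}5,\qquad\alpha_2=\frac{\ka(\tau-3)}{10}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\hat A_j=L_{j+2}+\eta L_{j+1}-V_j=A_j+O(h)$. Since $(1+\eta y)V(y)$ is quadratic, $V_{r+1}+\eta V_r=0$ for $r\ge2$. It follows that
\begin{equation}\label{hat}
[\hat A_i,\hat A_j]=(i-j)\bigl(\hat A_{i+j+2}+\eta\hat A_{i+j+1}\bigr).
\end{equation}
Let $v_0=\Omega$, and let $V_{j,i}$ be the coefficient of $h^i$ in $V_j$. At order $h^r$, equation \eqref{whit} is the recursion
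\begin{equation}\label{rec}
A_jv_r=f_j,\qquad f_j=-\tau L_{j+1}v_{r-1}+\sum_{i=1}^rV_{j,i}\,v_{r-i}.
\end{equation}
Suppose it has been solved below order $r$, with $v_i\in\Mc_{i(2+\omega)}$. Then $\hat A_j\sum_{i<r}h^iv_i=-h^rf_j+O(h^{r+1})$, and applying \eqref{hat} to this partial sum gives \eqref{cocycle}.

We check that $f_j\in\Mc_{N-j-\omega}$ for $N=r(2+\omega)$. For $i\ge1$, the coefficient $V_{j,i}$ vanishes unless $j\le i+1$, and then $j+\omega\le i(2+\omega)$; this handles the sum. For the first term with $j\ge1$, use $L_{j+1}=A_{j-1}+\delta_{j2}/\ka$ and Lemma~\ref{l.solve}(i). For $j=0$, the operator $L_1$ has weight $\omega<2$. Lemma~\ref{l.solve}(ii) now gives $v_r\in\Mc_{r(2+\omega)}$.

By uniqueness $v_r$ does not depend on $\omega$. Its monomials have at most $r(2+\omega)/\omega$ factors, and we let $\omega\uparrow2$.

For $r=1$ the nonzero right sides in \eqref{rec} are $f_0=-\tau L_1\Omega$ and $f_2=(1-2\tau)\Omega/\ka$. The nonzero values of the $A_j$ on the two monomials in \eqref{v1} are
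\[
A_2L_{-1}\Omega=5\Omega/\ka,\qquad A_0L_{-1}\Omega=3L_1\Omega,\qquad A_0L_1^2\Omega=2L_1\Omega/\ka.
\]
This gives \eqref{v1}.
\end{proof}

\subsection{From the module to differential operators}

For a polynomial $\xi$, put
\[
K_\xi=\xi(x)\del_x+\Delta\xi'(x),\qquad Z_\xi=K_\xi+\xi(y)\del_y+\delta\xi'(y),\qquad\delta=\frac3{4\ka}-\frac12.
\]
Write $Z_i$ for $Z_\xi$ with $\xi(u)=u^i$, so that $Z_0=T$. We have $[Z_i,Z_j]=(j-i)Z_{i+j-1}$, which is the relation satisfied by the $L_{1-i}$. Hence there is a linear map $\pi$ from $\Mc$ to differential operators with $\pi(\Omega)=1$ and $\pi(L_{1-i}v)=Z_i\pi(v)$ for $i\ge0$.

\begin{lemma}\label{l.bpz}
For every $v\in\Mc$ there is $Q$ in the algebra generated by $y$ and the $Z_i$ such that
\[
B\,\pi(v)+\sum_{j\ge0}y^j\,\pi(L_{j+2}v)=QR_0.
\]
\end{lemma}

\begin{proof}
We first compute $[B,Z_\xi]$. We have $B=-\ka\del_y^2+K_f$ with $f(u)=1/(y-u)$. Since $\ka(1+2\delta)=3/2$,
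\begin{align*}
[-\ka\del_y^2,Z_\xi]&=-2\ka\xi'(y)\del_y^2-\tfrac32\xi''(y)\del_y-\ka\delta\xi'''(y),\\
[K_f,Z_\xi]&=2\xi'(y)K_f+K_\chi,\qquad \chi(u)=\frac{\xi'(u)-2\xi'(y)}{y-u}-\frac{\xi(u)-\xi(y)}{(y-u)^2}.
\end{align*}
Taylor expansion at $u=y$ shows that $\chi$ is a polynomial in $u$ and $y$, with $\chi(y)=-\frac32\xi''(y)$ and $\chi'(y)=-\frac23\xi'''(y)$. For $\xi=u^i$ it is $-\sum_{j=0}^{i-2}(i+j+1)y^ju^{i-2-j}$. Adding the two commutators and using $(\frac23-\ka)\delta=-c/12$, we obtain
\begin{equation}\label{BZ}
BZ_i=(Z_i+2iy^{i-1})B-Y_i,\qquad Y_i=\sum_{j=0}^{i-2}(i+j+1)y^jZ_{i-2-j}+\tfrac c{12}i(i-1)(i-2)y^{i-3}.
\end{equation}

Now let $\Theta(v)=\sum_jy^j\pi(L_{j+2}v)$, a finite sum by Lemma~\ref{l.solve}(i). Apply \eqref{comm} to compute $\Theta(L_{1-i}v)$. The terms with $j\le i-2$ contribute $Y_i\pi(v)$. Those with $j\ge i-1$, reindexed, contribute $\sum_j(j+2i)y^{j+i-1}\pi(L_{j+2}v)$. Since $Z_iy^j=y^jZ_i+jy^{j+i-1}$, we get
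\[
\Theta(L_{1-i}v)=(Z_i+2iy^{i-1})\Theta(v)+Y_i\pi(v).
\]
Together with \eqref{BZ}, this shows that $B\pi(v)+\Theta(v)$ is multiplied on the left by $Z_i+2iy^{i-1}$ when $v$ is replaced with $L_{1-i}v$. For $v=\Omega$ it equals $B+y/\ka=R_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.formal}]
Take $v$ from Lemma~\ref{l.vector}. By Lemma~\ref{l.bpz} and $T\pi(v)=\pi(L_1v)$, there is a series $Q$ with coefficients in the algebra generated by $y$ and the $Z_i$ such that
\[
R_\e\pi(v)=QR_0-\sum_{j\ge0}y^j\,\pi\bigl((L_{j+2}+\eta L_{j+1}-V_j)v\bigr)=QR_0.
\]
Define
\[
\Dc=\Gamma\,\zeta^{\gamma-1}\pi(v)\,\zeta^{1-\gamma}.
\]
Then \eqref{normal} gives $\Lc_\e\Dc=\Gamma(\zeta^\gamma Q\zeta^{-\gamma})\Lc_0$. Conjugating $Z_i$ by a power of $\zeta$ adds a multiple of the polynomial $\sigma_i=(y^i-x^i)/(y-x)$. Hence $\Gamma\zeta^\gamma Q\zeta^{-\gamma}\in\Wc[[\e]]$.

Translating back through \eqref{fourier}, with $y=x+\ka\del_w$, we have
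\[
\zeta^{\gamma-1}Z_i\zeta^{1-\gamma}=x^i\del_x-w\sigma_i\del_w+\bigl[i\Delta x^{i-1}+i(\delta-1)y^{i-1}+(1-\gamma)\sigma_i\bigr].
\]
The bracket vanishes at $y=x$ because $\Delta+\delta=\gamma$, so it is divisible by $\del_w$. This operator therefore lies in $\Ac$, kills constants, and is sent to $x^i\del_x$ by $D\mapsto D^\infty$. The coefficients of $\Gamma-1$ are also polynomials in $x,y$ that vanish at $y=x$, so $\Gamma^\infty=1$. Thus $D_j\in\Ac$ and $D_j1=0$, and $\Dc^\infty$ is obtained from $v$ by substituting $x^i\del_x$ for $L_{1-i}$. Its stated form follows from Lemma~\ref{l.vector}, and \eqref{v1} becomes \eqref{first}. Finally $D_1=\rho(y^2-x^2)/(4\ka)=\frac\rho4(2x\del_w+\ka\del_w^2)$.
\end{proof}

\begin{remark}
The next step of \eqref{rec} gives
\[
v_2=\bigl(\tfrac12\alpha_1^2L_{-1}^2+\alpha_1\alpha_2L_{-1}L_1^2+\tfrac12\alpha_2^2L_1^4+\alpha_3L_{-2}+\alpha_4L_0L_1+\alpha_5L_1\bigr)\Omega,
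\]
where $\alpha_3=(3\tau^2+2\tau-3)/35$, $\alpha_4=\ka(39-26\tau-4\tau^2)/175$ and $\alpha_5=-\ka c\alpha_3/2-2\alpha_4-(1-\ka)^2\tau^2/4$. At $\beta=2$ and $\beta=1$ the resulting polynomials $P_{1i}$, $P_{2i}$ agree with Tables 1 and 2 of \citet{B3}, which were computed by entirely different means.
\end{remark}

\section{Regularity of the limit laws}\label{s.4}

From now on, $C$ and $\theta$ denote positive constants that may change from line to line. They may depend on $\beta$, $k$, $M$ and the orders of expansion and differentiation, but never on $\e$ or $a$. We write $\jb x=(1+x^2)^{1/2}$. The only input we need about the limit laws is the following.

\begin{fact}[RRV; BV, Theorem 1.7 and Section 4]\label{f.bv}
Let $X$ solve $dX_t=\sqrt{2\ka}\,db_t+(t-X_t^2)\,dt$ from $X_x=w$, restarting at $+\infty$ after each explosion to $-\infty$. Then $F_k(x,w)$ is the probability of fewer than $k$ explosions. It is nondecreasing in both variables and solves $\Lc_0F_k=0$ on $\R^2$. It tends to $F_k(x,\infty)$ as $w\to\infty$, and to $F_k(x,-\infty):=F_{k-1}(x,\infty)$ as $w\to-\infty$.
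\end{fact}

By interior parabolic regularity, $F_k$ is smooth on $\R^2$.

\subsection{Two barriers}

\begin{lemma}\label{l.barrier}
Given $M\ge0$, there are $\theta,x_0,C>0$ and positive smooth functions $\Psi,\Phi$ such that the following hold for all sufficiently small $\e\ge0$, for $x\ge x_0$ and $w\in I_\e$.
\begin{enumerate}[(i)]
\item $\Lc_\e\Psi\le0$ for $w\ge-M-1$. Moreover $\Psi\ge1$ at $w=-M-1$, and $\Psi\le Ce^{-\theta x}$ for $w\ge-M$.
\item $\Lc_\e\Phi\le0$ for $w\le0$ and $x\le\e^{-1/3}$. Moreover $e^{\theta x}\le\Phi\le2e^{\theta x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $v=w+M+1\ge0$ and $\Psi_1=e^{-\gamma xv}$, where $\gamma=1/(2\ka)$. Then
\[
\Lc_\e\Psi_1\le\gamma x\bigl(w^2-\tfrac12xq+\tfrac{1+\ka}2\e\bigr)\Psi_1.
\]
For $v\le1$ we have $q\ge\frac12$, so the right side is negative for large $x$. For $v\ge1$ it is at most $Ce^{-\gamma x/2}$. Take $\Psi=\Psi_1+C'e^{-\gamma x/2}$ with $C'$ large.

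(ii) Put $v=w+\sqrt x$ and $W=\jb v^{-1}$. Then
\[
\Lc_0W=-(\sqrt x-w)\frac{v^2}{\jb v^3}+\ka\frac{2v^2-1}{\jb v^5}+O(x^{-1/2}),
\]
and $\sqrt x-w\ge\max(\sqrt x,|v|)$ for $w\le0$. When $|v|\le\frac12$, the second term is bounded above by a negative constant. When $|v|\ge\frac12$ and $x$ is large, the first two terms sum to at most $-\frac12|v|^3/\jb v^3$. Hence $\Lc_0W\le-3\theta$ for some $\theta>0$, and $\Phi=e^{\theta x}(1+W)$ satisfies $\Lc_0\Phi\le-\theta e^{\theta x}$. Since $\jb w^2\le Cx\jb v^2$, we also have $(\Lc_\e-\Lc_0)\Phi=O(\e x^2e^{\theta x})$, which is negligible for $x\le\e^{-1/3}$.
\end{proof}

\subsection{Derivative bounds}

\begin{lemma}\label{l.reg}
Let $D\in\Ac$.
\begin{enumerate}[(i)]
\item $|DF_k|\le C\jb x^C$ on $\R^2$. As $w\to\pm\infty$, $DF_k(x,w)\to D^\infty F_k(x,\pm\infty)$ locally uniformly in $x$.
\item For $w\ge-M$ we have $|F_k-\1_{x>0}|\le Ce^{-\theta|x|}$. If $D1=0$, then also $|DF_k|\le Ce^{-\theta|x|}$ there.
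\item There is $D'\in\Ac$ with $w^2\del_wDF_k=D'F_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Tails.} The process $\Psi(t,X_t)$ is a nonnegative supermartingale until $X$ reaches $-M-1$. So $1-F_k\le1-F_1\le Ce^{-\theta x}$ for $x\ge x_0$ and $w\ge-M$.

For $x\le-1-\ka$ we have $\Lc_0\arctan w\le-1$. In this range of times, whatever the current position, an explosion therefore occurs within time $2\pi$ with probability at least $\frac12$. By the Markov property, $F_k\le Ce^{-\theta|x|}$ for $x<0$. This proves the first part of (ii).

We also need the following bound, for any starting point $(x,w)$ and $t\ge2\max(x,x_0)$:
\begin{equation}\label{late}
\P(X\text{ explodes after time }t)\le Ce^{-\theta t}.
\end{equation}
Indeed, the supermartingale $\Phi$ shows that $X$ stays in $(-\infty,0)$ throughout $[t/2,t]$ with probability at most $2e^{-\theta t/2}$. Otherwise $X$ visits $[0,\infty]$ during this interval, and then explodes again with probability at most $1-F_1(t/2,0)$.

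\emph{Derivatives in $x$.} The process $t\mapsto X_{x+t}$ is an adapted functional of $t\mapsto\sqrt{2\ka}\,b_t+xt$, where $b$ is a Brownian motion started at $0$, and the functional does not depend on $x$. Let $E_j$ be the event that its $k$th explosion occurs at a time in $(j-1,j]$, so that $1-F_k(x,w)=\sum_{j\ge1}\P_x(E_j)$. By the Cameron-Martin formula,
\[
\P_{x+r}(E_j)=\E_x\Bigl[\1_{E_j}\exp\Bigl(\frac{r\,b_j}{\sqrt{2\ka}}-\frac{r^2j}{4\ka}\Bigr)\Bigr].
\]
Differentiating at $r=0$ and applying Cauchy-Schwarz gives $|\del_x^i\P_x(E_j)|\le Cj^{i/2}\P_x(E_j)^{1/2}$. By \eqref{late}, $\P_x(E_j)\le Ce^{-\theta j}$ once $j\ge C\jb x$. Summing over $j$, we find $|\del_x^iF_k|\le C\jb x^C$, uniformly in $w$. The interpolation inequality $\|f^{(i)}\|\le C(\|f\|+\|f\|^{1/2}\|f^{(2i)}\|^{1/2})$ for sup norms on unit intervals, together with the tail bounds, then gives $|\del_x^iF_k|\le Ce^{-\theta|x|}$ for $i\ge1$ and $w\ge-M$.

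\emph{Derivatives in $w$.} Write $F^{i,j}=\del_x^i\del_w^jF_k$. We claim that
\begin{equation}\label{wbound}
|F^{i,j}|\le C\jb x^C\jb w^{-j-1}\qquad(j\ge1).
\end{equation}
We induct on $j$, and on $i$ for fixed $j$. Differentiating $\Lc_0F_k=0$ shows that $\phi=F^{i,j}$ satisfies $\ka\del_w\phi-(w^2-x)\phi=f$, where
\[
f=2(j-1)wF^{i,j-1}+(j-1)(j-2)F^{i,j-2}-F^{i+1,j-1}-iF^{i-1,j}.
\]
By induction $|f|\le C\jb x^C\jb w^{1-j}$. For any $v\ge w$ we have
\[
\phi(w)=H(v)\phi(v)-\frac1\ka\int_w^vH(r)f(r)\,dr,\qquad H(v)=\exp\Bigl(-\frac1\ka\int_w^v(r^2-x)\,dr\Bigr).
\]
The primitive $F^{i,j-1}$ of $\phi$ is $O(\jb x^C)$. By the mean value theorem, every interval of length $l$ thus contains a point $v$ with $|\phi(v)|\le C\jb x^C/l$. If $|w|\ge8\jb x^{1/2}$, choose such a $v$ in $[w+1,w+2]$. Then $H(r)\le e^{-w^2(r-w)/2\ka}$ on $[w,v]$, and \eqref{wbound} follows. Otherwise choose $v$ in $[w,w+1/\jb x]$. Then $H\le C$ and $\jb w\le C\jb x^{1/2}$, and \eqref{wbound} follows again.

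This argument uses only values to the right of $w$. Applied to $F_k-\1_{x>0}$ on $|x|\ge1$, $w\ge-M$, it gives \eqref{wbound} there with $e^{-\theta|x|}$ in place of $\jb x^C$. The bounds in (i) and (ii) follow. So do the limits in (i): each $F^{i,0}$ converges locally uniformly as $w\to\pm\infty$ because $F^{i,1}$ is integrable in $w$, and $w^rF^{i,j}\to0$ for $j\ge1$, $r\le j$.

\emph{Part (iii).} The relations $[w^2\del_w,\del_w]=-2w\del_w$ and $[w^2\del_w,w\del_w]=-w^2\del_w$ show that $w^2\del_w\Ac\subset\Ac+\Ac\,w^2\del_w$. Finally, $w^2\del_wF_k=(\del_x+\ka\del_w^2+x\del_w)F_k$.
\end{proof}

\section{Comparison with the matrix model}\label{s.5}

Fix $N\ge1$ and put
\[
U_k=F_k+\sum_{j=1}^N\e^jD_jF_k.
\]
Write $\Lc_\e=\Lc_0+\e\Lc'+\e^2\Lc''$; both $\Lc'$ and $\Lc''$ lie in $\Ac+\Ac\,w^2\del_w$. By Proposition~\ref{p.formal}, the terms of $\Lc_\e U_k$ of order at most $\e^N$ vanish. Lemma~\ref{l.reg} bounds the remaining ones, so that
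\begin{equation}\label{residual}
|\Lc_\e U_k|\le C\e^{N+1}\jb x^C\qquad\text{on }\R^2.
\end{equation}
On the strip $z_-\le z\le z_+$, define $\bar U_k$ to be $U_k$ for $z\ge0$ and $U_{k+1}$ for $z\le0$. It is continuous across $z=0$ by Lemma~\ref{l.reg}(i) and Fact~\ref{f.bv}.

Throughout this section $\e$ is small, and $R$ is a fixed multiple of $\log^2(1/\e)$. Thus $e^{-\theta R}$ is smaller than any power of $\e$, while $\e^{1/2}R^C\to0$.

\subsection{Maximum principles}

On $I_\e$ the operator $\Lc_\e$ is backward parabolic in $x$. No boundary data are needed at $w_+$.

\begin{lemma}\label{l.max}
Let $f$ be continuous on $[x_1,x_2]\times[w_1,w_2]$, where $x_1\ge-R$ and $[w_1,w_2]\subset I_\e$. Suppose that $f$ is smooth with $\Lc_\e f\ge0$ for $w>w_1$. Then $f$ attains its maximum on one of the sides $x=x_2$, $w=w_1$, $w=w_2$. The last side may be omitted if $w_2=w_+$.
\end{lemma}

\begin{proof}
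Adding a small multiple of $x$, we may assume $\Lc_\e f>0$. At a maximum with $x<x_2$ and $w_1<w<w_2$ we would have $\Lc_\e f\le0$. The same holds at a maximum with $x<x_2$ and $w=w_+$. Indeed, there $q=0$, the coefficient of $\del_w$ is negative, and $\del_wf\ge0$.
\end{proof}

Apply this to $1-G_1-\Psi$ on $[x,x_2]\times[-M-1,w_+]$ and let $x_2\to\infty$. Since $G_k$ is nonincreasing in $\ell$, we conclude that
\begin{equation}\label{tail}
1-G_k\le1-G_1\le Ce^{-\theta x}\qquad\text{for }x\ge x_0,\ \ell\ge0,\ w\ge-M.
\end{equation}

In the strip the second order coefficient has the opposite sign, but the equation is close to a transport equation.

\begin{lemma}\label{l.strip}
Let $[z_1,z_2]$ be $[z_-,0]$ or $[0,z_+]$, and let $[x_1,x_2]\subset[-R,R]$. Suppose that $f$ is continuous on $[x_1,x_2]\times[z_1,z_2]$, and smooth with $|\Lc_\e f|\le\varrho$ for $z_1<z<z_2$. Then for $x\ge x_1+1$,
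\[
|f(x,z)|\le\sup|f(\cdot,z_1)|+2\e\varrho+e^{2-1/\e}\sup|f|.
\]
\end{lemma}

\begin{proof}
In the coordinate $z$, we have $\Lc_\e=(1+\eta x)\del_x-\alpha\del_z^2+b\,\del_z$, where
\[
\alpha=\ka z^2(z_+-z)(z-z_-),\qquad b=1+O(\e^2R).
\]
In either case $0\le\alpha\le C\e^3(z_2-z)$. For $t>0$, consider
\[
\psi=\sup|f(\cdot,z_1)|+2\varrho(z-z_1)+e^{(2(z-z_1)-(x-x_1))/\e}\sup|f|+t\log\frac\e{z_2-z}.
\]
Each term is nonnegative. Applying $\Lc_\e$ gives at least $\varrho$ for the second term, a nonnegative result for the third, and a positive result for the fourth. Hence $\Lc_\e(\pm f-\psi)<0$. The function $\pm f-\psi$ is nonpositive on $x=x_1$ and on $z=z_1$, and tends to $-\infty$ as $z\to z_2$. At a positive maximum we would have $\Lc_\e(\pm f-\psi)\ge0$, a contradiction. So $|f|\le\psi$, and we let $t\downarrow0$.
\end{proof}

\subsection{Induction on the eigenvalue}

\begin{proposition}\label{p.compare}
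For all $k,N,K\ge1$, the following hold uniformly for $|x|\le K\log^2(1/\e)$:
\begin{align*}
(\mathrm P_k)\qquad&G_k-U_k=O(\e^N)\qquad\text{for }1\le\ell\le\infty,\\
(\mathrm S_k)\qquad&G_k-\bar U_k=O(\e^N)\qquad\text{for }-\infty\le\ell\le1.
\end{align*}
\end{proposition}

\begin{proof}
We prove $(\mathrm P_1)$, $(\mathrm S_1)$, $(\mathrm P_2),\dots$ in this order, each for all $N$ and $K$. Take $R=2K\log^2(1/\e)$.

\emph{Proof of $(\mathrm P_k)$.} Let $f=G_k-U_k$ on $[-R,R]\times I_\e$. It is bounded by a constant, and $|\Lc_\e f|\le C\e^{N+1}R^C$ by \eqref{residual}.

We first show that $f=O(\e^N)$ on the side $w=w_-$. For $k\ge2$ this follows from \eqref{glue} and $(\mathrm S_{k-1})$, because $\bar U_{k-1}=U_k$ at $z=z_-$. For $k=1$ we have $G_1=0$ on this side. By Lemma~\ref{l.reg}(i) and (iii), every $z$-derivative of $U_1$ on $z<0$ is $O(\jb x^C)$ and tends to zero as $z\uparrow0$, since $F_1(x,-\infty)=0$. Taylor's theorem then gives $U_1(x,w_-)=O(\e^{N+1}R^C)$.

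Now we cover the rectangle in three steps.
\begin{itemize}
\item On $[R/2,R]\times[0,w_+]$, both $G_k$ and $U_k$ equal $1+O(e^{-\theta R})$, by \eqref{tail} and Lemma~\ref{l.reg}(ii). So $f=O(\e^N)$ there.
\item On $[R/2,R]\times[w_-,0]$, Lemmas~\ref{l.max} and~\ref{l.barrier}(ii) give
\[
|f|\le C\bigl(e^{-\theta R}\Phi+\e^N+\e^{N+1}R^C(R-x)\bigr).
\]
In particular $f(R/2,w)=O(\e^N)$, now for all $w\in I_\e$.
\item On $[-R,R/2]\times I_\e$, Lemma~\ref{l.max} gives $|f|\le C\bigl(\e^N+\e^{N+1}R^C(R-x)\bigr)$.
\end{itemize}
This proves $(\mathrm P_k)$.

\emph{Proof of $(\mathrm S_k)$.} Lemma~\ref{l.strip} carries information from $z_-$ to $z_+$, whereas $(\mathrm P_k)$ controls the error at $z_+$. We therefore show that the error at $z_-$ is close to a smooth function, and that such a function cannot die out while crossing the strip.

By Fact~\ref{f.special}(ii), $G_k$ at $z=z_-$ is the distribution function of $\lambda_k$ in the null ensemble with parameters $(n-1,p-1)$. The scaled variable of that ensemble is an affine function $(1+O(\e^3))x+O(\e)$ of ours. Applying $(\mathrm P_k)$ to it at $\ell=1$, we find a smooth function $\phi$ on $[-R,R]$ such that
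\[
(G_k-\bar U_k)(x,z_-)=\phi(x)+O(\e^N).
\]
By Lemma~\ref{l.reg}(i), $\phi$ and each of its derivatives is $O(R^C)$.

Let $\|\cdot\|_r$ be the sup norm on $[-R+2r,R]$, and put $f=G_k-\bar U_k-\phi$. Then $|\Lc_\e f|\le C\e^N+2|\phi'|$ for $z\ne0$ in the open strip. Applying Lemma~\ref{l.strip} to the two halves in turn, we get
\begin{equation}\label{transport}
\|f(\cdot,z)\|_{r+1}\le C\bigl(\e^N+\e\|\phi'\|_r\bigr)\qquad\text{for all }z\in[z_-,z_+].
\end{equation}
At $z=z_+$ we have $f=-\phi+O(\e^N)$ by $(\mathrm P_k)$, so $\|\phi\|_{r+1}$ obeys the same bound. Approximating $\phi'$ by a finite difference of step $\e^{1/2}$ gives
\[
\|\phi'\|_r\le C\bigl(\e^{-1/2}\|\phi\|_r+\e^N\|\phi^{(2N+1)}\|_r\bigr).
\]
Hence $\|\phi\|_{r+1}\le C(\e^N+\e^{1/2}\|\phi\|_r)$. Starting from $\|\phi\|_0=O(R^C)$, we reach $\|\phi\|_r=O(\e^N)$ at $r=2N+1$. Then $\e\|\phi'\|_r=O(\e^N)$ as well, and \eqref{transport} gives $(\mathrm S_k)$.
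\end{proof}

\section{Application to Wishart and Gaussian models}\label{s.6}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Take the $D_j$ from Proposition~\ref{p.formal}. By Lemma~\ref{l.reg}(ii), each $D_jF_k$ is bounded for $w\ge-M$, uniformly in $a$. Let $R=\log^2(1/\e)$. For $|x|\le R$, Proposition~\ref{p.compare} with $N=J+1$ gives \eqref{main}; note that $\bar U_k=U_k$ for $0\le\ell\le1$.

For $x>R$, both $G_k$ and the expansion are $1+O(e^{-\theta R})$, by \eqref{tail} and Lemma~\ref{l.reg}(ii). For $x<-R$ the expansion is $O(e^{-\theta R})$, while $G_k(x,w)\le G_k(-R,w)=O(\e^{J+1})$ by the case already proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.rate}]
We may assume that $n\wedge p$ is large. The shifts of $n$ and $p$ are of relative size $O(\e^3)$. So the variable $x^\circ$ of the corollary and the variable $x$ of \eqref{scaling} satisfy $x^\circ=(1+O(\e^3))x+O(\e)$. Similarly $w^\circ=w^*+O(\e^2\jb{w^*})$, where
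\[
w^*=\e^{-1}\bigl(1-\sqrt{n_*/p_*}\,(\ell-1)\bigr)=\frac w{1+a\e w}.
\]
Thus $w\ge-M-1$ and $\arctan w^\circ-\arctan w=O(\e)$. By Lemma~\ref{l.reg}, both $\jb x\del_xF_k$ and $\jb w^2\del_wF_k$ are bounded on this range. Hence $F_k(x^\circ,w^\circ)=F_k(x,w)+O(\e)$, and we apply \eqref{main} with $J=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.null}]
By Fact~\ref{f.special}(i), the null ensemble with parameters $(n,p)$ is the case $\ell=0$ of the ensemble with parameters $(p,n+1)$. The shifted dimensions of the latter are $p+\frac{1-\ka}2$ and $n+\frac{1-\ka}2$, and $\e$, $\tau$, $\lambda(x)$ are symmetric in them. Apply Theorem~\ref{t.main} at $w=\infty$, to order $\e^{2J+1}$. By Lemma~\ref{l.reg}(i) the expansion is $\Dc^\infty F$, so Proposition~\ref{p.formal} gives \eqref{null} and \eqref{first}.

If \eqref{first} vanished identically for some $\tau\in[0,1]$, the density $F'$ would be a multiple of $e^{\alpha x^3}$ for some $\alpha\in\R$. No such function is a probability density on $\R$. By compactness the sup norm of \eqref{first} is bounded away from zero for $\tau\in[0,1]$, and the rate is exact.
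\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.G}]
Fix $p=N$, put $\ell=1+\mu\sqrt{N/n}$, and let $n\to\infty$. By the central limit theorem, $(S-n)/\sqrt n$ converges in law to the perturbed $\beta$-Hermite matrix. Meanwhile $a\to0$, and the quantities $\e$, $w$ and $(\lambda(x)-n)/\sqrt n$ converge to the $\e$, $w$ and $\lambda(x)$ of the statement. The constant in Theorem~\ref{t.main}, applied with $M+1$, does not depend on $n$. So \eqref{main} passes to the limit at continuity points of the limiting distribution function, and then at all $x$ by right continuity. The case $\mu=0$ follows in the same way from Theorem~\ref{t.null}.
\end{proof}

\end{document}
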